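\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\no}[1]{{:}#1{:}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\title[The Gross--Neveu Field at Weak Coupling]{Breaking of Chiral Symmetry in the Regularized Gross--Neveu Field at Arbitrarily Weak Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ flavors of massless staggered fermions on the square lattice with the Gross--Neveu interaction. We prove that the discrete chiral symmetry is spontaneously broken at every sufficiently small coupling $\lambda>0$, provided $N$ is even and exceeds a constant that does not depend on $\lambda$. The condensate is $\exp(-\frac{\pi}{2\lambda}[1+O(1/N+\lambda|\log\lambda|)])$, and in physical units the long-range order is uniform in the ultraviolet cutoff. The proof chooses the normal ordering anew on every length scale and absorbs the resulting mass term into the Dirac operator. The dressed state so obtained serves as a trial state in a Peierls argument.
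\end{abstract}

\maketitle

\section{Introduction}

The Gross--Neveu field \cite{GN} consists of $N$ flavors of fermions in two space-time dimensions, which interact through the square of the scalar density
\begin{equation}
\rho_x:=\frac1N\sum_{f=1}^N\psi^f_x\bar\psi^f_x .
\end{equation}
We regularize it on the torus $\zz^2/L\zz^2$, with $L$ a multiple of $4$. The $\psi^f_x,\bar\psi^f_x$ are Grassmann variables, antiperiodic in both directions. The free (staggered) Dirac operator is $D=D_1+D_2$, where
\[
D_\mu=\tfrac12(S_\mu-S_\mu^{-1}),\quad (S_1\phi)(x)=\phi(x+e_1),\quad (S_2\phi)(x)=(-1)^{x_1}\phi(x+e_2).
\]
For a bare mass $m_0$ and a coupling $\lambda>0$, the expectation $\langle\,\cdot\,\rangle_{m_0}$ is defined by the weight
\begin{equation}\label{model}
\exp\Bigl(-\sum_f\bar\psi^f(D+m_0)\psi^f+\frac{N\lambda}2\sum_x\rho_x^2\Bigr).
\end{equation}
At $m_0=0$ this is invariant under the chiral transformation
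\begin{equation}\label{chiral}
\psi_x\to(-1)^{x_1+x_2}\psi_x,\qquad\bar\psi_x\to-(-1)^{x_1+x_2}\bar\psi_x,
\end{equation}
which reverses the sign of $\rho$. We always take $N$ even. The massless theory is then equivalent to a real field $\sigma$ with the probability distribution
\begin{equation}\label{nu}
\nu(d\sigma)=\mathrm{const}\cdot\det(D+\sigma)^N\prod_xe^{-N\sigma_x^2/2\lambda}\,d\sigma_x .
\end{equation}
This measure is even, and $\nu(\sigma_x\sigma_y)=\lambda^2\langle\rho_x\rho_y\rangle_0$ for $x\ne y$.

Gross and Neveu predicted that the symmetry \eqref{chiral} is broken however weak the coupling is. The reason is the gap equation
\begin{equation}\label{gap}
1=\lambda\int_{[-\pi,\pi]^2}\frac{dp}{(2\pi)^2}\,\frac1{m^2+\sin^2p_1+\sin^2p_2},
\end{equation}
whose solution $m$ is of order $e^{-\pi/2\lambda}$ in lattice units. The cutoff is therefore removed by letting $\lambda\to0$ \emph{with $N$ fixed}.

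The rigorous results known to us do not reach this regime. The ultraviolet limit has been constructed when a mass or a finite volume keeps the effective coupling small \cite{GK,FMRS,Du}. Kopper, Magnen and Rivasseau \cite{KMR} proved the existence of two phases, with exponential decay of the fermion propagator, for a fixed cutoff and large $N$. Fabbri and Goller \cite{FG} recently proved long-range order for large $N$ in three lattice versions of the model, using reflection positivity. Both proofs compare $\sigma$ with a minimum of the mean-field potential. The depth of that minimum is of order $Ne^{-\pi/\lambda}$ per site, so such a comparison needs $N$ to grow as $\lambda\to0$. (For related models at strong coupling, see \cite{SS,GoK}.)

We shall prove that there are absolute constants $N_0$ and $\lambda_0>0$ such that, for all even $N\ge N_0$ and all $0<\lambda\le\lambda_0$,
\begin{equation}\label{goal}
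\liminf_{m_0\downarrow0}\,\liminf_{L\to\infty}\,\langle\rho_x\rangle_{m_0}=\exp\Bigl(-\frac\pi{2\lambda}\bigl[1+O(N^{-1}+\lambda|\log\lambda|)\bigr]\Bigr)>0 .
\end{equation}
Here $L$ runs through the multiples of a suitable integer. The precise statements are Theorem \ref{main} and Corollary \ref{cor}.

The gap equation is related to an idea of Lieb and Siedentop \cite{LS}. Normal ordering refers to a Dirac operator, and this need not be the bare one. If it is chosen so as to absorb the quadratic terms that the interaction produces, one obtains a non-perturbative starting point. Applied once to \eqref{model}, this prescription gives \eqref{gap} up to terms of order $1/N$. We normal order on every scale, in the framework of the Wick-ordered fermionic renormalization group \cite{GK,Sa}. As in \cite{LS}, the iteration is controlled by an invariant set of bounds on ratios. On the last scale the mass term is moved into the Dirac operator.

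An expansion of this kind converges only while the effective coupling is small, and the broken phase lies beyond that range. We get around this as follows. On a scale where the coupling is still very small, we multiply $\nu$ by a weight $\Phi$ which penalizes a uniform condensate but does not penalize domain walls. The coupling of the penalized theory goes on growing, and its susceptibility exceeds the inverse strength of the penalty while the expansion still converges. Jensen's inequality then shows that $\nu(\Phi)$ is exponentially small. This is the input needed for a Peierls argument for block fields \cite{GJS,FL}.

Sections 2 and 3 construct the dressed state, and Section 4 derives the long-range order. The last section discusses what the result does and does not say.

\section{Calculation of the Normal Ordered Interaction}

Constants $c,C$ never depend on $N$, $\lambda$, $L$ or the scale index $j$. We shall fix parameters $M,H,\eta,\bar g,a,\lambda_0,N_0$ in this order, and constants may depend on those already fixed.

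Write $(\E_GF)(\psi)=\int F(\psi+\xi)\,d\mu_G(\xi)$, where $\mu_G$ is the Gaussian Grassmann integral with $\int\xi^f_x\bar\xi^{f'}_y\,d\mu_G=\delta_{ff'}G(x,y)$. Normal ordering with respect to $G$ is $\no{F}_G:=\E_{-G}F$. Introducing commuting sources $t_x$, we have
\begin{equation}\label{gen}
\nu\bigl(e^{N\sum t_x\sigma_x}\bigr)=\mathrm{const}\cdot\E_{D^{-1}}e^{V_0}\big|_{\psi=0},\qquad V_0=\frac{N\lambda}2\sum_x(t_x+\rho_x)^2 .
\end{equation}
We work on $\zz^2$ and return to the torus in the proof of Theorem \ref{dressed}.

The signed translations and reflections
\begin{gather*}
(T_1\phi)(x)=(-1)^{x_2}\phi(x+e_1),\qquad(T_2\phi)(x)=\phi(x+e_2),\\
(I_\mu\phi)(x)=(-1)^{x_\mu}\phi(x-2x_\mu e_\mu)
\end{gather*}
commute with $D_1$ and $D_2$. They act in this way on $\psi$ and $\bar\psi$, and without the signs on $t$. An \emph{interaction} is a series $V=\sum_XV(X)X$ over monomials $X$ in $\psi,\bar\psi,t$ that is invariant under $T_1$, $T_2$ and the flavor group $U(N)$. Constant terms are always discarded. We call $V$ \emph{symmetric} if it is also real, invariant under $I_1$ and $I_2$, and invariant under \eqref{chiral} combined with $t\to-t$. With $|X|$ the degree of $X$, put
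\[
\|V\|_h:=\frac1N\sum_{X\bmod\zz^2}|V(X)|\,h^{|X|}(1+\diam X)^2,\qquad\|G\|:=\sum_x(1+|x|)^2|G(0,x)| .
\]
The first sum is over translation classes, that is, it is a sum per site. We write $|V|_h$ and $|G|_1$ for the same quantities without the quadratic weights. These also make sense on a torus.

\begin{lemma}\label{tree}
Let $G$ commute with $T_1,T_2$, and let $G(x,y)=(v_x,v'_y)$ with vectors of norm at most $2$. Then $\|\E_{\pm G}V\|_h\le\|V\|_{h+2}$, and the truncated expectations satisfy
\begin{equation}\label{treebound}
\frac1{k!}\|\E^T_G(V_1,\dots,V_k)\|_h\le\|G\|^{k-1}\prod_{i=1}^k\|V_i\|_{h+4}.
\end{equation}
Hence, on the ball $\|G\|\,\|V\|_{h+4}\le\frac12$, we have $\|\log\E_Ge^V\|_h\le2\|V\|_{h+4}$, and this map has Lipschitz constant $4$. The same holds without weights, also on a torus. If the integration is over auxiliary fermions with $K$ interchangeable flavors, then $\|G\|$ is to be replaced by $(N/K)\|G\|$.
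\end{lemma}

\begin{proof}
We use the tree formula with the Gram bound \cite{GK,Le}; see also \cite[Appendix D]{GMR}. It writes the truncated expectation of monomials $X_1,\dots,X_k$ as a sum over two choices: the factors left unintegrated, and $k-1$ contractions that join the $X_i$ into a tree. Each term is the product of the unintegrated factors, the $k-1$ propagators, and a number of modulus at most $2^p$, where $p$ counts the remaining factors. The case $k=1$ gives the first assertion.

For $k\ge2$, the weight of the resulting monomial is at most the product of the weights of the $X_i$ and of the tree lines. Sum over the $X_i$ starting from the leaves. By invariance, a sum over the monomials containing a given variable $\psi^f_x$ or $\bar\psi^f_x$ is at most $1/N$ times the sum over translation classes with one marked factor. (For the auxiliary fermions it is $1/K$ times this sum.) Each line thus gives $\|G\|$, and a vertex $X$ with $d$ tree lines gives $d!\binom{|X|}d(h+2)^{|X|-d}$. There are $(k-2)!/\prod(d_i-1)!$ trees with degrees $d_i$. Since $\sum_dd\binom{|X|}d(h+2)^{|X|-d}\le(h+4)^{|X|}$, this proves \eqref{treebound}. The remaining assertions follow by summing over $k$.
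\end{proof}

Next we separate the scales. Let $\cP$ be the four-dimensional space of functions of period $2$ in both directions. An operator commuting with even translations acts on $\phi(x)e^{iq\cdot x}$, where $\phi\in\cP$ and $q\in[-\frac\pi2,\frac\pi2]^2$, by a $4\times4$ matrix, its \emph{symbol}. The matrices $\gamma_\mu=S_\mu|_\cP$ are anticommuting Hermitian involutions, and $D$ has the symbol $i\sum\gamma_\mu\sin q_\mu$.

Let $M$ be a large odd integer. Let $\chi$ be smooth, radial and non-increasing, equal to $1$ for $|q|\le\frac14$ and to $0$ for $|q|\ge\frac12$. Put $\chi_0=1$ and $\chi_j=\chi$ for $j\ge1$, and define propagators by their symbols:
\begin{gather*}
E_j(q)=i\sum_\mu\gamma_\mu M^j\sin(q_\mu/M^j),\\
G_j=\chi_j(q)E_j(q)^{-1},\qquad G'_j=\chi(Mq)E_j(q)^{-1},\qquad\Gamma_j=G_j-G'_j .
\end{gather*}
Thus $G_0=D^{-1}$. The symbols of the $\Gamma_j$ are uniformly smooth, so $\|\Gamma_j\|\le C$. The absolute values of all these operators have scalar symbols bounded by $\pi/(2|q|)$, and hence diagonal elements at most $\pi/\sqrt2<4$. The polar decomposition therefore gives the representation required in Lemma \ref{tree}.

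Put $\alpha(q)=\chi(q/2)$, $A(x)=\pi^{-2}\int\alpha(q)e^{iq\cdot x}dq$ and
\[
\cA(x,y):=M^{-1/2}\,\mathbf 1(x-y\in2\zz^2)\,A(x/M-y).
\]
By Poisson summation, $\cA$ maps $\phi e^{iq\cdot y}$ to $M^{-1/2}\alpha(q)\phi e^{iq\cdot x/M}$. Its transpose maps $\phi e^{iq\cdot x}$ to $M^{3/2}\alpha(Mq)\phi e^{iMq\cdot y}$. Consequently
\begin{equation}\label{split}
G_j=\Gamma_j+\cA G_{j+1}\cA^T .
\end{equation}
The \emph{rescaling} $\cL$ is the substitution $\psi\to\cA\psi$, $\bar\psi\to\cA\bar\psi$, $t_x\to M^{-1}t_{[x/M]}$, where $[\,\cdot\,]$ denotes the nearest lattice point. Since $M$ is odd, $\cA T_\mu=T_\mu^M\cA$. Also, $\cA$ commutes with $I_\mu$ and with \eqref{chiral}. So $\cL$ preserves symmetry.

We now identify the terms that $\cL$ does not contract. Say that a monomial has type $(p,r)$ if it contains $p$ factors $\psi$, $p$ factors $\bar\psi$ and $r$ sources. Let $J_\mu$ be the average of the two plain shifts by $\pm e_\mu$. For $i=(k,l)\in\{0,1\}^2\times\{0,1\}^2$ and a unit square $\square$, put
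\[
P_i=(-1)^{k\cdot x}J_1^{l_1}J_2^{l_2},\qquad\rho^i_\square=\frac1{4N}\sum_{x\in\square}\sum_f(P_i\psi^f)_x\bar\psi^f_x .
\]
We write $i=0$ for $k=l=0$, and call $i$ \emph{on-site} if $l=0$. Apart from moving the square, the maps $I_1,I_2,T_1,T_2$ multiply $\rho^i$ by $(-1)^{l_1}$, $(-1)^{l_2}$, $(-1)^{k_1+l_2}$, $(-1)^{k_2}$. These sixteen sign patterns are distinct. The interactions
\[
\cO_i=\frac N2\sum_\square(\rho^i_\square)^2,\quad\cY=N\sum_xt_x\rho_x,\quad\cT=\frac N2\sum_xt_x^2,\quad\cZ_\mu=\sum_f\bar\psi^fD_\mu\psi^f
\]
are symmetric. By Parseval's identity on a square,
\begin{equation}\label{initial}
V_0=\lambda\Bigl(\sum_{i\text{ on-site}}\cO_i+\cY+\cT\Bigr).
\end{equation}

Let $W$ be symmetric. It has no term of type $(0,1)$, by chiral symmetry. Evaluate its terms with $p+r=2$, per site, on fields of period $2$ and a constant source. On such fields the $\rho^i$ do not depend on the square and form a basis of the flavor-singlet bilinears. A $U(N)$-invariant quartic polynomial is a quadratic form in these bilinears, and the form is determined by the coefficients of the monomials with two different flavors. The sign patterns then force the result to be
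\begin{equation}\label{local}
\frac N2\sum_ig^i(\rho^i)^2+N\zeta\,t\rho^0+\frac N2\,w\,t^2 .
\end{equation}
The term of type $(1,0)$ is $\sum_f\bar\psi^fF\psi^f$, where $F$ commutes with $T_1,T_2$. Hence $F=\sum_vF_vS_1^{v_1}S_2^{v_2}$. Chiral symmetry gives $F_v=0$ unless $v_1+v_2$ is odd. Since $I_\mu S_\mu I_\mu=-S_\mu^{-1}$, reversing $v_\mu$ multiplies $F_v$ by $(-1)^{v_\mu}$. The symbol of $F$ is therefore $i\sum z_\mu\gamma_\mu q_\mu+O(q^2)$.

We call $g^i,\zeta,w,z_\mu$ the \emph{couplings} of $W$, and abbreviate $g=g^0$. They are bounded by $C\|W\|_1$. Each of $\cO_i,\cY,\cT,\cZ_\mu$ has its own coupling equal to $1$ and the others equal to $0$.

\begin{lemma}\label{contract}
If $M$ is large enough, then $\|\cL W\|_{4h}\le M^2\|W\|_h$ for every interaction, and likewise without weights. For symmetric $W$, the rescaling preserves the couplings. If these vanish, then $\|\cL W\|_{4h}\le\frac14\|W\|_h$.
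\end{lemma}

\begin{proof}
The constants in this proof do not depend on $M$. We have
\[
\sum_y|\cA(x,y)|(1+|y-x/M|)^2\le CM^{-1/2}.
\]
If $X$, with sites $x_s$, produces $Y$, with sites $y_s$, then
\[
1+\diam Y\le(1+M^{-1}\diam X)\prod_s(1+|y_s-x_s/M|).
\]
There are $M^2$ old sites per new site. So the norm of a term of type $(p,r)$ is multiplied by at most $M^2(C/M)^{p+r}$. This proves the first bound, and gives a factor $C/M$ when $p+r\ge3$.

Since $\cA\phi=M^{-1/2}\phi$ on $\cP$, the expression \eqref{local} is preserved. The symbol $F(q)$ becomes $M\alpha(q)^2F(q/M)$, so $z_\mu$ is preserved too.

Suppose now that the couplings vanish, and let $p+r=2$. Tile $\zz^2$ by $2\times2$ cells, and assign to each monomial $X$ a cell that it meets, covariantly under even translations. Form $X^\flat$ by moving each fermion to the site of the same parity class in that cell, and each source to a fixed corner. Then $\sum W(X)X^\flat=0$, because each cell contributes four times \eqref{local}. It remains to estimate $\cL(X-X^\flat)$, averaged over even translates of $X$. Put $\Delta=2+\diam X$.

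If $\Delta\le M$, move one factor at a time. Moving a fermion gains a factor $C\Delta/M$, since $A$ is a Schwartz function. Moving a source gives zero unless it changes $[x/M]$, and this happens for at most a fraction $C\Delta/M$ of the translates. If $\Delta>M$, estimate $X$ and $X^\flat$ separately, with new weight at most $C\Delta^2/M^2$. In both cases the result is at most $C/M$ times the old weight.

For type $(1,0)$, the operator $F$ annihilates the product of an element of $\cP$ with an affine function. In $\sum_{x'}F(x,x')\cA(x',y)$ we may therefore subtract from $A(x'/M-y)$ its first-order Taylor polynomial at $x'=x$. The remainder, summed over $y$ with the weight $(1+|y-x/M|)^2$, is at most $C|x-x'|^2/M^2$. This turns the factor $CM$ into $C/M$.
\end{proof}

We fix such an $M$. If $W$ is one of $\cO_i,\cY,\cT,\cZ_\mu$, then $\cL W-W$ has vanishing couplings. Summing a geometric series shows that $\|\cL^jW\|_h$ is bounded uniformly in $j$ and $N$. On scale $j$ we write a symmetric interaction as
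\begin{equation}\label{decomp}
W=\cL^j\Bigl(\sum_ig^i\cO_i+\zeta\cY+w\cT+\sum_\mu z_\mu\cZ_\mu\Bigr)+R,
\end{equation}
where $R$ has vanishing couplings. We call the first term the \emph{local part}.

The interaction on scale $j$ will be $\no{W}_{G_j}$. Integrating out the field with propagator $\Gamma_j$ and rescaling gives $\no{W^+}_{G_{j+1}}$, where
\begin{equation}\label{step}
W^+=\cL\,\E_{G'_j}\log\E_{\Gamma_j}\exp\bigl(\no{W}_{G_j}\bigr).
\end{equation}

\begin{lemma}\label{onestep}
For each $H\ge32$ there is a $C_1\ge1$ with the following property. Suppose that $0<g\le1/C_1$, that all couplings of $W$ have modulus at most $2g$, and that $\|R\|_H\le g$. Put $\delta=C_1(g+N^{-1}+\|R\|_H/g)$. Then, with errors at most $\delta g^2$, the couplings of $W^+$ are
\begin{equation}\label{flow}
g^i+b^i_j(g^i)^2,\qquad\zeta+b_jg\zeta,\qquad w+b_j\zeta^2,\qquad z_\mu,
\end{equation}
and its remainder satisfies $\|R^+\|_{2H}\le\frac14\|R\|_H+C_1g^2$. Here $b_j=b_j^0$ obeys
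\begin{equation}\label{b}
0\le b_j-\tfrac2\pi\log M\le CM^{-2j}.
\end{equation}
Moreover $|b_j^i|\le b_j$ for all $i$, and $b^i_j\le0$ for on-site $i\ne0$.
\end{lemma}

\begin{proof}
We have $\|W\|_H\le Cg$. By Lemma \ref{tree}, $W^+=\cL(W+Q+Q')$, where $Q$ is quadratic in $W$, $\|Q\|_{H/2}\le Cg^2$ and $\|Q'\|_{H/2}\le Cg^3$. With Lemma \ref{contract} this gives the bound on $R^+$. In $Q$ we may replace $W$ by its local part, at the cost $Cg\|R\|_H$.

Because of the normal ordering, $2Q$ is the sum of all graphs in which two copies of $W$ are joined by lines $G_j$, minus the same sum with lines $G_j'$. No line joins a vertex to itself. After telescoping the difference, one line is $\Gamma_j$, which is summable, and the others are bounded.

Each vertex is $N$ times a polynomial in $t$ and the singlets $N^{-1}\sum_f\psi^f_x\bar\psi^f_y$. For given couplings its kernel does not depend on $N$, and it is summable with weights, uniformly in $j$. A graph with $s$ lines and $s'$ closed flavor loops is $N^{2-s+s'}$ times such a polynomial, and $s'\le s/2$. So all graphs contribute $O(g^2/N)$, except those with one line and those with two lines forming a flavor loop. Their couplings can be computed on the original lattice, since $\cL^j$ preserves couplings. There the two propagators are $f_jD^{-1}$ and $f_{j+1}D^{-1}$, with $f_0=1$ and $f_j=\chi(M^jq)$ for $j\ge1$.

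A one-line graph has $p+r\le2$ only if one of its vertices is a $\cZ_\mu$. The free leg of that vertex then carries the symbol $f_j-f_{j+1}$, which vanishes near $q=0$. Such a graph has no couplings.

A loop through $\cZ_\mu$ is a diagonal element of $P_i(f_j^2-f_{j+1}^2)D^{-1}D_\mu D^{-1}$. It vanishes by chiral symmetry if $l=0$, and by reflection symmetry otherwise.

On periodic fields and a constant source, the remaining loops give
\[
\frac N2b_j(g\rho^0+\zeta t)^2+\frac N2\sum_{i\ne0}b^i_j(g^i\rho^i)^2
\]
per site. Mixed terms are absent because the result has the form \eqref{local}. With $\mathsf s=\sum\gamma_\mu\sin q_\mu$,
\[
b^i_j=\int\frac{dq}{(2\pi)^2}\,(f_j^2-f_{j+1}^2)\,\frac{\Tr\bigl(P_i(q)\,\mathsf s\,P_i(q)\,\mathsf s\bigr)}{(\sin^2q_1+\sin^2q_2)^2}.
\]
This proves \eqref{flow}. The symbols $P_i(q)$ have norm at most $1$, so $|b^i_j|\le b_j$. For on-site $i$ the trace is $4\sum(-1)^{k_\mu}\sin^2q_\mu$, which gives $b^i_j=0$ or $-b_j$ when $k\ne0$. Finally, $\pi^{-2}\int(\chi(q)^2-\chi(Mq)^2)|q|^{-2}dq=\frac2\pi\log M$, and \eqref{b} follows.
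\end{proof}

\section{Determination of the Dressed State}

On the last scale we shall need the massive propagator
\[
G_j^m:=G_j(1+mG_j)^{-1},\qquad j\ge1,\quad0<m\le1 .
\]
Its symbol is $\chi(E_j+m\chi)^{-1}$, so it too has the representation required in Lemma \ref{tree}. The derivatives of order $s$ of this symbol are $O((|q|+m)^{-1-s})$. The dyadic piece with $|q|+m\sim2^im$ therefore has a kernel of $\ell^1$ norm $O(2^{-i}/m)$, and
\begin{equation}\label{massive}
|G^m_j|_1\le c_0/m .
\end{equation}
Enlarge $c_0$ so that $\|\no{W}_{G_j}\|_5\le c_0$ whenever $W$ is a local part with couplings of modulus at most $2$. We fix $H=16(c_0+3)^2$.

Since $G_0(x,x)=0$, we have $V_0=\no{V_0}_{G_0}$, and we start with $W_0=V_0$. Given $W_j$, form $W_j^+$ by \eqref{step}. Then substitute $t\to\kappa_jt$, with $\kappa_j$ chosen so that $\zeta=g$ again. The result is $W_{j+1}$. We denote the coupling $g$ of $W_j$ by $g_j$, its remainder by $R_j$, and the corresponding number $\delta$ by $\delta_j$. We also put $V_j=\no{W_j}_{G_j}$.

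For $p\in\{\frac14,\frac12\}$, let $\cD_p$ be the set of symmetric interactions \eqref{decomp} with
\begin{gather*}
\zeta=g>0,\qquad|w/g-1|\le p,\qquad|z_\mu/g|\le p,\qquad\|R\|_H\le\eta g,\\
-p\le g^i/g\le1+p\quad(i\text{ on-site}),\qquad|g^i/g|\le p\quad(\text{other }i).
\end{gather*}
By \eqref{initial}, $W_0\in\cD_{1/4}$, with $g_0=\lambda$ and $R_0=0$.

\begin{lemma}\label{invariant}
There are $\eta\in(0,1)$ and $\bar g\in(0,1/H)$ such that the following holds for all sufficiently large $N$. If $W_j\in\cD_p$ and $g_j\le\bar g$, then $W_{j+1}\in\cD_p$, $\|R^+_j\|_{2H}\le\eta g_j/2$, $g_j<g_{j+1}\le\frac32g_j$, and
\begin{equation}\label{running}
\Bigl|\frac1{g_j}-\frac1{g_{j+1}}-b_j\Bigr|\le C\delta_j\le\frac{b_j}2,\qquad|\log\kappa_j|\le C\delta_jg_j\le\frac14\log\frac{g_{j+1}}{g_j}.
\end{equation}
\end{lemma}

\begin{proof}
We can make $\delta_j$ as small as we like by taking $\eta$, $\bar g$ and $1/N$ small. By \eqref{flow}, the couplings $g$ and $\zeta$ of $W_j^+$ both equal $g_j+b_jg_j^2+O(\delta_jg_j^2)$. This gives \eqref{running} and the bounds on $g_{j+1}$. If $C_1\bar g\le\eta/4$, then $\|R_j^+\|_{2H}\le\eta g_j/2$. Since $\kappa_j\le2$, the same bound holds for $\|R_{j+1}\|_H$.

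Up to errors $O(\delta_jg_j)$, the ratios $r=g^i/g$, $r=z_\mu/g$ and $r=w/g$ are mapped to
\[
r+g_j(b^i_jr^2-b_jr),\qquad r-g_jb_jr,\qquad r+g_jb_j(1-r),
\]
respectively. These maps are increasing on $[-2,2]$. Each moves both endpoints of the allowed interval inward by at least $g_jb_j/8$. At $\pm p$ this uses $|b^i_j|\le b_j$, and at $1+p$ it uses $b_j^i\le0$ for on-site $i\neq0$. The inward motion dominates the errors.
\end{proof}

Let $\lambda\le\lambda_0\le\bar g/8$. Let $j_*$ be the first index with $g_*:=g_{j_*}\ge\lambda_0$, so that $g_*\le2\lambda_0$. On scale $j$, the source $t_y$ is conjugate to the block field
\begin{equation}\label{block}
s^{(j)}_y=\kappa_0\cdots\kappa_{j-1}\,M^{-j}\sum_{[x/M^j]=y}\sigma_x .
\end{equation}
We put $u_y:=a\,s^{(j_*)}_y/g_*$ with a small constant $a>0$, and define the penalty
\begin{equation}\label{penalty}
\Phi=\prod_y\phi_y^K,\qquad\phi_y=(1-u_y^2+u_y^4)\prod_{|y'-y|=1}\bigl(1+2(u_y-u_{y'})^2\bigr).
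\end{equation}
It is even and strictly positive. We shall need both $K=\lfloor g_*N\rfloor$ and $K=0$.

The penalty is itself a fermionic integral. Indeed, $\phi_y$ is a product of twelve factors $1+\omega\cdot u$. The linear forms $\omega\cdot u=\sum_{y'}\omega_{y'}u_{y'}$ are $u_y$ times the four primitive twelfth roots of unity, and $\pm i\sqrt2(u_y-u_{y'})$. For each of them, place at $y$ auxiliary fermions $\theta^f_\omega,\bar\theta^f_\omega$, $f=1,\dots,K$, with propagator $1$. Multiplying $\nu$ by $\Phi$ amounts to shifting the sources on scale $j_*$ by
\[
\hat t_y=\frac a{g_*N}\sum_\omega\omega_y\sum_{f=1}^K\theta^f_\omega\bar\theta^f_\omega
\]
and integrating over $\theta$. Thus $V=V_{j_*}$ is replaced by
\begin{equation}\label{vphi}
V^\Phi=V+\log\int\exp\bigl(V(t+\hat t)-V(t)\bigr)\,d\mu_1(\theta).
\end{equation}
From now on $W_{j_*+1}$ is computed from $V^\Phi$ instead of $V_{j_*}$.

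\begin{lemma}\label{insert}
If $a$ is small enough and $\lambda_0N\ge2$, then $W_{j_*+1}\in\cD_{1/2}$, and both $\kappa_{j_*}$ and $g_{j_*+1}/g_*$ lie in $[\frac12,2]$.
\end{lemma}

\begin{proof}
For $K=0$ this is Lemma \ref{invariant}. Otherwise, note that $\sum_\omega|\omega_y|\le27$, and that the shift increases diameters by at most $2$. If $27aH^2\le1$, convexity of $h\mapsto\|V\|_h$ gives
\[
\|V(t+\hat t)-V(t)\|_{H-3}\le9\bigl(\|V\|_{H-3+27aH^2}-\|V\|_{H-3}\bigr)\le243\,aH^2\|V\|_{H-2}\le Cag_* .
\]
Since $N/K\le2/g_*$, Lemma \ref{tree} applies for small $a$ and yields $\|V^\Phi-V\|_{H-7}\le Cag_*$. The family of forms $\omega$ is invariant under translations, reflections, change of sign and complex conjugation, so $V^\Phi$ is symmetric.

By the Lipschitz bound and Lemma \ref{contract}, the replacement changes $W^+_{j_*}$ by at most $Cag_*$ in the norm $\|\cdot\|_{2H}$. Without it, the next interaction lies in $\cD_{1/4}$ and $\|R_{j_*}^+\|_{2H}\le\eta g_*/2$. The assertions follow for small $a$.
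\end{proof}

We continue in $\cD_{1/2}$ up to the first index $n$ with $g_n\ge\bar g$, so that $g_n\le2\bar g$. On that scale we dress the fermions with a mass.

\begin{theorem}\label{dressed}
If $\lambda_0$ is small enough, there is a $c_1>0$ with the following property. Let $N$ be even and sufficiently large, independently of $\lambda$. Let $\lambda\le\lambda_0$ and $K\in\{0,\lfloor g_*N\rfloor\}$. Then there is an $h\ge c_1$ such that, for every sufficiently large multiple $L$ of $4M^n$, the probability measure
\[
\nu'=\mathrm{const}\cdot\Phi\,e^{g_*Nh\sum_yu_y}\,\nu
\]
and the number $\bar u=\nu'(u_y)$ satisfy
\begin{equation}\label{dressedbounds}
10h\le\bar u\le\tfrac1{10},\qquad\nu'\bigl((u_y-\bar u)^4\bigr)\le C/N^2 .
\end{equation}
\end{theorem}

\begin{proof}
We first pass to the torus. On scale $j$ its side is $L/M^j$. The operators $G_j,\Gamma_j,\cA$ act on antiperiodic functions by the same symbols, and \eqref{split} still holds. Perform the steps above on the torus, with the same numbers $\kappa_j$, and call the resulting interactions $V^L_j$. The steps from $V_j$ to $V_{j+1}$ involve only $\log\E_{\Gamma_j}\exp$, linear substitutions and \eqref{vphi}, so the massless propagators do not occur in them.

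Let $V_j^\circ$ be $V_j$ wrapped around the torus. We claim that $|V_j^L-V_j^\circ|_{H-2}\to0$ as $L\to\infty$, for $j\le n$. Assume this for $j$. For large $L$, Lemma \ref{tree} then expresses the next step as a series of multilinear maps that converges uniformly in $L$. It thus suffices to treat a fixed order, with polynomial inputs of finite range. This is a finite sum of connected graphs. It differs from its wrapped infinite-volume version only by terms that wind around the torus. These contain a line of length of order $L$ and tend to zero. The substitutions commute with wrapping. This proves the claim.

In particular, all the series converge, and \eqref{gen} becomes
\begin{equation}\label{exact}
\nu\bigl(\Phi\,e^{N\sum t_ys^{(n)}_y}\bigr)=\mathrm{const}\cdot\E_{G_n}e^{V_n^L}\big|_{\psi=0},\qquad|t_y|\le H-2 .
\end{equation}

Now put $t=H/2+t'$ and $m=g_nH/2\le1$. We have $\cL^n\cT=\cT$. At $t\equiv1$ we have $\cL^n\cY=-\sum_f\bar\psi^f\alpha^2\psi^f$, where $\alpha^2$ is the operator with symbol $\alpha(q)^2$. Hence, up to a constant,
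\[
V_n^L(H/2+t')=-m\sum_f\bar\psi^f\alpha^2\psi^f+\frac{NwH}2\sum_yt'_y+U(t'),\qquad|U|_5\le(c_0+3)g_n .
\]
In this bound the local part contributes $c_0g_n$. The remainder and the finite-volume error contribute at most $g_n$ each, and one more $g_n$ is reserved for later.

We absorb the quadratic term into the Dirac operator. Since $\alpha^2G_n=G_n$, this replaces $G_n$ by $G_n^m$ in \eqref{exact}. By \eqref{massive} and the choice of $H$, we have $|G^m_n|_1|U|_5\le\frac18$. Lemma \ref{tree} gives
\begin{equation}\label{last}
|\log\E_{G_n^m}e^U|_1\le2(c_0+3)g_n\le g_nH/8 .
\end{equation}
Let $k=n-j_*$ and $\kappa=\kappa_{j_*}\cdots\kappa_{n-1}$. By \eqref{block}, the source $t\equiv H/2$ produces $\nu'$, with
\begin{equation}\label{hu}
h=\frac{\kappa H}{2aM^k},\qquad\bar u=\frac{a}{g_*\kappa M^k}\,\nu'(s^{(n)}_y).
\end{equation}
Reading off the coefficient of $t'_y$ and using $|w/g_n-1|\le\frac12$, we find
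\[
g_nH/8\le\nu'(s_y^{(n)})\le g_nH .
\]
By \eqref{running} and Lemma \ref{insert},
\[
c/\lambda_0\le k\le C/\lambda_0,\qquad\kappa^{\pm1}\le2(4\bar g/\lambda_0)^{1/4}.
\]
Therefore
\[
\frac h{\bar u}\le\frac{4\kappa^2g_*}{a^2g_n}\le\frac{64}{a^2}\Bigl(\frac{\lambda_0}{\bar g}\Bigr)^{1/2},\qquad\bar u\le C\lambda_0^{-5/4}M^{-c/\lambda_0}.
\]
We fix $\lambda_0$ so small that both right sides are at most $\frac1{10}$. From now on $k$ and $\kappa^{\pm1}$ are bounded by constants, so $h\ge c_1$.

It remains to bound the fluctuations. In $V^\Phi$ on the torus, replace $t_y$ by $t_y+\tau_y$. Carry the variables $\tau_y$ through the last $k$ steps without rescaling them. In the unweighted norms give each of them a factor $\varrho$, with $\varrho=1$ initially. Lemma \ref{tree} and the first bound of Lemma \ref{contract} remain valid with these inert variables.

Dividing $\varrho$ by a constant larger than $1$ divides the norm of the $\tau$-dependent part by at least that constant. We do this once before each step and once at the end. In this way that part has norm at most $g_j$ on scale $j$, and is small enough for Lemma \ref{tree} to apply. Since $k$ is bounded, \eqref{last} holds in the presence of $\tau$ with some $\varrho\ge c$.

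The coefficient of $\tau_y^r$ in $\log\nu'(\exp N\sum\tau_ys_y^{(j_*)})$ is thus at most $CN\varrho^{-r}$. For $r\le4$, the $r$-th cumulant of $u_y$ is therefore $O(N^{1-r})$. This proves the last inequality in \eqref{dressedbounds}.
\end{proof}

\section{Properties of the Massless Field}

Theorem \ref{dressed} concerns a modified measure in an external field. We transfer the information to $\nu$ by reflection positivity. This property of lattice Gross--Neveu models is established in \cite{FG}; we include a short proof for our model.

\begin{lemma}\label{rp}
The measure $\nu$ is translation invariant, and it is reflection positive with respect to all coordinate lines that bisect bonds.
\end{lemma}

\begin{proof}
The operator $D$ commutes with $T_1$, $T_2$ and $\phi(x)\mapsto(-1)^{x_1x_2}\phi(x_2,x_1)$. So $\nu$ is invariant under translations and under exchange of the axes. It suffices to consider the reflection $\vartheta x=(1-x_1,x_2)$.

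Let $D_+$ be the restriction of $D$ to the half $1\le x_1\le L/2$, and let $\Pi$ project on the two boundary rows of this half. Identify the other half with it through $\vartheta$. We have $D(\vartheta x,\vartheta y)=D(y,x)$ for $x,y$ in the half, and antiperiodicity gives both rows of crossing bonds the same sign. Hence
\[
D+\sigma=\begin{pmatrix}B&-\frac12\Pi\\ \frac12\Pi&\tilde B^T\end{pmatrix},\qquad B=D_++\sigma,\quad\tilde B=D_++\sigma\circ\vartheta .
\]
The Schur complement and Cauchy--Binet formulas give
\[
\det(D+\sigma)=\sum_{I,J}4^{-|I|}\bigl[\det B\,\det(B^{-1})_{IJ}\bigr]\bigl[\det\tilde B\,\det(\tilde B^{-1})_{IJ}\bigr].
\]
Here $I,J$ are sets of boundary sites of equal size, and the brackets are real polynomials. So the determinant is a positive combination of products $F(\sigma)F(\sigma\circ\vartheta)$, with $F$ depending on one half only. The same is then true of the density \eqref{nu}.
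\end{proof}

We may therefore use the chessboard estimate \cite{FILS,FL}, which says the following. Tile the torus by $\mathcal N$ congruent rectangles, an even number in each direction. Let $F\ge0$ be a function of the field in one rectangle, and let $F_Q$ be its reflected copy in the rectangle $Q$. Then, for every set $\mathcal S$ of rectangles,
\begin{equation}\label{chess}
\nu\Bigl(\prod_{Q\in\mathcal S}F_Q\Bigr)\le\nu\Bigl(\prod_{\text{all }Q}F_Q\Bigr)^{|\mathcal S|/\mathcal N}.
\end{equation}

\begin{theorem}\label{main}
There are absolute constants $N_0$, $\lambda_0>0$ and $C$ with the following property. For every even $N\ge N_0$ and every $0<\lambda\le\lambda_0$ there are a number $\Sigma>0$, an odd integer $\ell$ and a multiple $L_0$ of $4\ell$ such that
\begin{equation}\label{lro}
\Sigma^2\le\nu(\sigma_B\sigma_{B'})\le C\Sigma^2 .
\end{equation}
Here $L$ is any multiple of $L_0$, and $\sigma_B,\sigma_{B'}$ are the averages of $\sigma$ over any two $\ell\times\ell$ blocks centered at points of $\ell\zz^2$. Moreover,
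\begin{equation}\label{scales}
\Bigl|\log\ell-\frac\pi{2\lambda}\Bigr|\le C\Bigl(\frac1{N\lambda}+|\log\lambda|\Bigr),\qquad|\log(\Sigma\ell)|\le C\Bigl(1+\frac{|\log\lambda|}N\Bigr).
\end{equation}
\end{theorem}

\begin{proof}
Let $\ell=M^{j_*}$, and let $\Omega=(L/\ell)^2$ be the number of blocks. Choose $L_0$ so that Theorem \ref{dressed} holds for all its multiples and both values of $K$. The conditions imposed on $N$ below do not involve $\lambda$.

First take $K=0$. By \eqref{chess} for single blocks, and by convexity of the logarithm of a moment generating function,
\[
\nu\bigl(e^{g_*Nhu_y}\bigr)\le\nu\bigl(e^{g_*Nh\sum u_y}\bigr)^{1/\Omega}\le e^{g_*Nh\bar u}\le e^{g_*Nh/10}.
\]
If $\lambda_0Nc_1\ge1$, it follows that $\nu(|u_y|>\frac1{10}+r)\le2e^{-r}$. Hence
\begin{equation}\label{fourth}
\nu(u_y^4)\le C .
\end{equation}

Now take $K=\lfloor g_*N\rfloor\ge g_*N/2$. From $\log(1+x)\le x$ and \eqref{dressedbounds} we get
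\[
\nu'(\log\phi_y)\le\nu'\Bigl(-u_y^2+u_y^4+2\sum_{|y'-y|=1}(u_y-u_{y'})^2\Bigr)\le-\bar u^2+8\bar u^4+\frac CN .
\]
Since $\Phi\nu$ is even, $\nu(\Phi)\le\nu(\Phi e^{g_*Nh\sum u_y})$. The right side is the reciprocal of $\nu'(\Phi^{-1}e^{-g_*Nh\sum u_y})$. Jensen's inequality therefore gives
\begin{equation}\label{key}
\frac1\Omega\log\nu(\Phi)\le K\nu'(\log\phi_y)+g_*Nh\bar u\le K\Bigl(-0.72\,\bar u^2+\frac CN\Bigr)\le-Kc_1^2
\end{equation}
for large $N$. Here we used $10c_1\le10h\le\bar u\le\frac1{10}$.

Put $v=c_1/2$. Call an edge $yy'$ of the block lattice \emph{good} if $u_y$ and $u_{y'}$ are both larger than $v$ or both smaller than $-v$. Otherwise call it \emph{bad}. On a bad edge $|u_y|\le|u_y-u_{y'}|+v$, so that
\[
1+u_y^2\le\bigl(1+2(u_y-u_{y'})^2\bigr)(1+2v^2),\qquad\text{and hence}\qquad\phi_y\ge\frac{1+u_y^6}{1+2v^2}\ge e^{-c_1^2/2}.
\]

The edges fall into four classes, each of which tiles the torus by parallel dominoes of two blocks. If all edges of one class are bad, then $\Phi\ge e^{-K\Omega c_1^2/2}$. By \eqref{key}, this event has probability at most $e^{-K\Omega c_1^2/2}$. Any $r$ edges include at least $r/4$ from one class. By \eqref{chess}, they are all bad with probability at most $z^r$, where
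\[
z=e^{-Kc_1^2/4}\le e^{-cN}.
\]

Suppose that two blocks $y\ne y'$ are not joined by a path of good edges. The boundary of the good cluster of $y$ is dual to a union of circuits, all of whose edges are bad. Either one of these circuits winds around the torus, or one of them surrounds $y$ or $y'$. In both cases there is such a circuit, of some length $r\ge4$, within distance $r$ of $y$ or $y'$. The probability of this is at most
\[
p=C\sum_{r\ge4}r^23^rz^r\le Ce^{-cN}.
\]
If $y$ and $y'$ are joined by good edges, then $u_yu_{y'}\ge v^2$. With \eqref{fourth} and the Schwarz inequality,
\[
\nu(u_yu_{y'})\ge v^2(1-p)-Cp^{1/2}\ge v^2/4
\]
for $N\ge N_0$. The same bound for $y=y'$ follows by the Schwarz inequality.

By \eqref{block}, $u_y=a\kappa_*\ell\sigma_B/g_*$, where $\kappa_*=\kappa_0\cdots\kappa_{j_*-1}$. Together with \eqref{fourth}, this proves \eqref{lro} with
\[
\Sigma=\frac{vg_*}{2a\kappa_*\ell}.
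\]

Finally, since $R_0=0$, Lemma \ref{onestep} gives $\|R_j\|_H\le2C_1g_j^2$ for $j\le j_*$. So $\delta_j\le C(g_j+1/N)$ on these scales. By \eqref{running},
\[
j_*\le C/\lambda,\qquad\sum_{j<j_*}g_j\le C|\log\lambda|,\qquad\sum_{j<j_*}g_j^2\le C .
\]
Summing the two estimates \eqref{running} over $j<j_*$ and using \eqref{b} gives \eqref{scales}.
\end{proof}

\begin{corollary}\label{cor}
Under the same assumptions, with $L$ running through the multiples of $L_0$,
\[
\frac\Sigma\lambda\le\liminf_{m_0\downarrow0}\,\liminf_{L\to\infty}\,\langle\rho_x\rangle_{m_0}\le\limsup_{m_0\downarrow0}\,\limsup_{L\to\infty}\,\langle\rho_x\rangle_{m_0}\le\frac{C\Sigma}\lambda .
\]
In particular, \eqref{goal} holds.
\end{corollary}

\begin{proof}
Let $\nu_t$ be the probability measure proportional to $e^{Nt\sum\sigma_x}\nu$, with $t=m_0/\lambda$. Differentiating \eqref{gen} gives $\nu_t(\sigma_x)=m_0+\lambda\langle\rho_x\rangle_{m_0}$.

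By \eqref{lro}, $\nu((\sum\sigma_x)^2)\ge L^4\Sigma^2$. Since $\nu$ is even and $\cosh\sqrt x$ is convex, $\nu(e^{Nt\sum\sigma_x})\ge\cosh(NtL^2\Sigma)$. The logarithm of the left side is convex in $t$, so
\[
\nu_t(\sigma_x)\ge\frac{\log\cosh(NtL^2\Sigma)}{NtL^2}\longrightarrow\Sigma\qquad(L\to\infty).
\]
For the upper bound, $\nu_t(\sigma_x)$ increases with $t$. Theorem \ref{dressed} with $K=0$ provides a positive value of $t$, independent of $L$, at which $\nu_t(u_y)\le\frac1{10}$, that is, $\nu_t(\sigma_x)\le C\Sigma$.
\end{proof}

\section{Interpretation of the Result}

We began with a theory that has no mass parameter and found that it selects a length $\ell$. If $\ell$ is taken as the physical unit, the lattice spacing tends to zero with $\lambda$. Theorem \ref{main} says that the renormalized block field $\sigma_B/\Sigma$ then has bounded variance and long-range order, with constants that do not depend on the cutoff. In this sense the symmetry breaking survives the removal of the cutoff at a fixed number of flavors. The exponent agrees with \eqref{gap} up to a relative error of order $1/N$. Perturbation theory predicts a correction of that order, so at fixed $N$ one should not expect $\Sigma$ to stay within a constant factor of its mean-field value.

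The mass $m$ used in Theorem \ref{dressed} is a variational parameter and not the physical mass. Self-consistency enters as the inequality $10h\le\bar u$: the condensate of the dressed fermions more than pays for the field that produces it. This inequality holds because the effective coupling grows by the large factor $\bar g/\lambda_0$ between the scales $j_*$ and $n$. Both $\bar g$ and $\lambda_0$ are small, which is why we never have to control a strongly coupled theory.

Several questions remain open. Our $N_0$ is very large, whereas symmetry breaking is expected for small numbers of flavors as well. We have not shown that the correlation functions converge as $\lambda\to0$. Nor have we proved exponential decay of the fermion propagator uniformly in the cutoff; at a fixed cutoff such decay is proved in \cite{KMR}.

\end{document}
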